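\documentclass[12pt,a4paper,twoside]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\rep}{rep}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\newtheorem{lemm}{Lemma}[section]
\newtheorem{prop}[lemm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}{Definition}
\numberwithin{equation}{section}

\title[Anosov property and small critical exponent]{Anosov property of discrete groups with small critical exponent in arbitrary rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Anosov property of a finitely generated subgroup of a semisimple Lie group can follow from the convergence of a single Poincar\'e series.
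If the critical exponent along a simple root is smaller than $1$, the group is virtually free, and it is Anosov exactly when its elements of infinite order are proximal.
If the exponent is smaller than $1/2$, the group is always Anosov.
No transversality, hyperbolicity or irreducibility is assumed.
This answers the higher rank version of a question of Kapovich, settled in rank one by Liu--Wang and Hou.
As an application, we determine which linear groups of exponent smaller than $1$ are relatively Anosov. Unlike in rank one, not all of them are.
\end{abstract}

\maketitle

\section*{Introduction}

A group of matrices with very sparse orbits leaves little room for relations or cancellations, and one expects it to resemble a Schottky group.
Sparseness is usually measured by the critical exponent of the Poincar\'e series.
To make this expectation a theorem, one has to pass from information on the group as a whole, the convergence of a series, to a uniform estimate on each of its elements.

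For Kleinian groups this is a classical theme.
In dimension three, the work of Bishop--Jones \cite{BJ} and the solution of Ahlfors' measure conjecture show that a finitely generated group of exponent smaller than $2$ is geometrically finite.
Kapovich \cite[Problem 1.6]{Ka} asked whether, in any dimension, an exponent smaller than $1$ forces geometric finiteness.
Liu--Wang first obtained convex cocompactness below a small constant depending on the dimension \cite{LW1}.
They recently answered the question in \cite{LW2}, for all torsion-free groups acting on proper $\mathrm{CAT}(-1)$ spaces.
Hou \cite{Ho} extended this to accessible groups with torsion, described the boundary map, and obtained convex cocompactness below $1/2$.

In higher rank, the role of convex cocompact groups is played by the \emph{Anosov groups} of Labourie \cite{La} and Guichard--Wienhard \cite{GW}, and that of geometrically finite groups by the \emph{relatively Anosov groups} \cite{KL}, \cite{ZZ}.
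We refer to \cite{Ca} for this dictionary.
The critical exponent still constrains the homology of the group \cite{CMW}.
However, as far as we know, no bound on an exponent was known to imply the Anosov property.
The usual criteria ask for a linear lower bound on the gaps between singular values \cite{KLP}, \cite{BPS}, or for some form of transversality \cite{GGKW}.
Summability of the gaps along rays produces boundary maps \cite{GGKW}, but does not make them transverse.

Our purpose is to answer Kapovich's question in arbitrary rank.
The proof in \cite{LW2} shows that the limit set is a Cantor set, and then uses Bowditch's theory of convergence actions on Cantor sets \cite{Bo1}.
In higher rank, the convergence property comes from the transversality of the limit set, and transversality is precisely what has to be proved.
We will see that it can fail for exponents arbitrarily close to $1/2$.

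We therefore estimate cancellations directly.
Cut a geodesic word in two.
The loss of norm in the product of the two halves is bounded by a sum of terms of the Poincar\'e series, one for each subword that meets the cut.
The difficulty is that a given element may appear many times in this sum.
This only happens for periodic subwords, and we control those by cutting them between two copies of an \emph{unbordered} word, where no shorter repetition can be centered.

We now fix some notation.
Let $G$ be a connected noncompact real semisimple Lie group with finite center, $\mu$ its Cartan projection, and $\alpha$ a simple restricted root.
Let $\Gamma$ be a finitely generated subgroup of $G$, and $|\gamma|$ the word length.
The \emph{Poincar\'e series along $\alpha$} is
\[ Q_\alpha(s)=\sum_{\gamma\in\Gamma}e^{-s\,\alpha(\mu(\gamma))}, \]
and its abscissa of convergence is the \emph{critical exponent} $\delta_\alpha(\Gamma)$.
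For $G=\SL(2,\R)$ or $\SL(2,\C)$, this is the usual exponent.

\begin{defi}[Anosov groups and proximal elements]
The group $\Gamma$ is \emph{$\alpha$-Anosov} if there exist $c,C>0$ such that $\alpha(\mu(\gamma))\ge c|\gamma|-C$ for all $\gamma\in\Gamma$.
An element $g\in G$ is \emph{$\alpha$-proximal} if $\lim_{n\to+\infty}\frac1n\alpha(\mu(g^n))>0$.
\end{defi}

By \cite{KLP} and \cite{BPS}, this is equivalent to the original definition of Anosov groups.
Our main result is the following.

\begin{theo}[Anosov criterion]\label{thm:anosov}
Let $\Gamma$ be a finitely generated subgroup of $G$, and $\alpha$ a simple root.
\begin{enumerate}
\item[$(i)$] If $Q_\alpha(1)<+\infty$, then $\Gamma$ is virtually free, and it is $\alpha$-Anosov if and only if all its elements of infinite order are $\alpha$-proximal.
\item[$(ii)$] If $Q_\alpha(1/2)<+\infty$, then $\Gamma$ is $\alpha$-Anosov.
\end{enumerate}
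\end{theo}

These hypotheses hold in particular when $\delta_\alpha(\Gamma)<1$ and $\delta_\alpha(\Gamma)<1/2$, respectively.

We can also describe what happens when some elements are not proximal.
We do so for linear groups, to which the general case reduces (see section \ref{sec:semisimple}).
Let $V=\R^d$ or $\C^d$, with $d\ge2$.
For $g\in\GL(V)$, denote by $\sigma_1(g)\ge\dots\ge\sigma_d(g)$ its singular values, and set
\[ \eps(g)=\frac{\sigma_2(g)}{\sigma_1(g)}. \]
Say that $g$ is \emph{proximal} if it has exactly one eigenvalue of maximal modulus, counted with multiplicity.
An element $\gamma$ of infinite order in a virtually free group $\Gamma$ has an attracting and a repelling fixed point in the Gromov boundary $\partial\Gamma$, denoted by $\gamma^+$ and $\gamma^-$.

\begin{theo}[Transversality criterion]\label{thm:boundary}
Let $\Gamma$ be an infinite finitely generated subgroup of $\SL(V)$ such that $\sum_{\gamma\in\Gamma}\eps(\gamma)<+\infty$.
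Then $\Gamma$ is virtually free, and there exist continuous equivariant maps $\xi$ and $\xi^*$, from $\partial\Gamma$ to the spaces of lines and of hyperplanes of $V$, with the following properties.
\begin{enumerate}
\item[$(i)$] If $\gamma_n\to\omega$ and $\gamma_n^{-1}\to\eta$ in $\Gamma\cup\partial\Gamma$, with $\omega,\eta\in\partial\Gamma$, then every accumulation point of $\gamma_n/\|\gamma_n\|$ has image $\xi(\omega)$ and kernel $\xi^*(\eta)$.
\item[$(ii)$] For $\omega\ne\eta$, we have $\xi(\omega)\subset\xi^*(\eta)$ if and only if $(\omega,\eta)=(\gamma^+,\gamma^-)$ for some nonproximal element $\gamma\in\Gamma$ of infinite order.
\item[$(iii)$] These pairs $(\omega,\eta)$ form finitely many $\Gamma$-orbits.
\end{enumerate}
\end{theo}

The flags $(\xi(\omega),\xi^*(\omega))$ make up the \emph{limit set} of $\Gamma$.
The group is \emph{transverse} if $\ell\not\subset H'$ for any two distinct flags $(\ell,H)$ and $(\ell',H')$ of its limit set.
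The definition of relatively Anosov groups is recalled in section \ref{sec:relative}.

\begin{theo}[Geometric finiteness criterion]\label{thm:relative}
Let $\Gamma$ be as in Theorem \ref{thm:boundary}, and not virtually cyclic.
The following are equivalent.
\begin{enumerate}
\item[$(i)$] The group $\Gamma$ is relatively Anosov.
\item[$(ii)$] The group $\Gamma$ is transverse.
\item[$(iii)$] Every nonproximal element of infinite order of $\Gamma$ has all its eigenvalues of modulus $1$.
\end{enumerate}
\end{theo}

In rank one, transversality is automatic, and these theorems give back the results of Liu--Wang and Hou for symmetric spaces.
In $\SL(3,\R)$, on the contrary, we construct free groups of exponent arbitrarily close to $1/2$ for which the three conditions above fail.

All three theorems rest on an estimate for products of matrices, in which no group appears.
A \emph{language} will mean a set of finite words over a finite alphabet $S$ that contains all the factors, i.e.\ the contiguous subwords, of its elements.
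Given matrices $(A_a)_{a\in S}$ in $\GL(V)$ and a word $w=a_1\dots a_n$, set $A_w=A_{a_1}\cdots A_{a_n}$.

\begin{theo}[Domination criterion]\label{thm:language}
Let $L$ be a language such that $\sum_{w\in L}\eps(A_w)<+\infty$.
Assume that $A_u$ is proximal for every nonempty word $u$ whose powers all belong to $L$.
Then there exist $c,C>0$ such that
\[ \forall w\in L,\quad \eps(A_w)\le Ce^{-c|w|}. \]
\end{theo}

When $L$ is the language of a subshift, the conclusion means, by the theorem of Bochi--Gourmelon \cite{BG}, that the associated cocycle has a dominated splitting.

The paper is organized as follows.
Section \ref{sec:prelims} collects what we need from linear algebra and from combinatorics on words.
In section \ref{sec:occ}, we count the occurrences of a word across a cut and relate them to cancellations.
Section \ref{sec:domination} contains the main estimate, Proposition \ref{prop:defect}, and the proof of Theorem \ref{thm:language}.
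Theorem \ref{thm:anosov} is deduced in section \ref{sec:anosov}, and Theorem \ref{thm:boundary} in section \ref{sec:boundary}.
In section \ref{sec:applications}, we prove Theorem \ref{thm:relative}, study degenerations of Anosov representations, and discuss the exponents.

The exponent $1/2$ is optimal in Theorem \ref{thm:anosov} $(ii)$, and the exponent $1$ is optimal for virtual freeness and in Theorem \ref{thm:language}.
The best exponent for the equivalence in Theorem \ref{thm:anosov} $(i)$ lies between $1$ and $2$, and we do not determine it.

\section{Preliminaries}\label{sec:prelims}

\subsection{Singular values and defect}

We equip $V$ with its standard norm, so that $\|g\|=\sigma_1(g)$ and $\eps(g)=\|\Lambda^2g\|/\|g\|^2\le1$.
Set
\[ \bar g=g/\|g\|\quad\text{and}\quad\kappa(g)=\|g\|\,\|g^{-1}\|=\sigma_1(g)/\sigma_d(g). \]
Let $U(g)$ be the line spanned by a longest axis of the image of the unit ball under $g$.
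It is unique when $\eps(g)<1$, and we make an arbitrary choice otherwise.
The singular value decomposition gives
\begin{equation}\label{eq:svd}
\bar g=p_g+r_g,
\end{equation}
where $p_g$ has rank one, norm one and image $U(g)$, and $\|r_g\|=\eps(g)$.
When $\eps(g)<1$, the kernel of $p_g$ is $U(g^*)^\perp$, where $g^*$ is the adjoint of $g$.

The distance between two lines is the sine of their angle.
For all $a,b,g\in\GL(V)$, we have
\begin{equation}\label{eq:lip}
\eps(agb)\le\kappa(a)\kappa(b)\,\eps(g)\quad\text{and}\quad\dist(U(gb),U(g))\le\kappa(b)\,\eps(g).
\end{equation}
The first inequality follows from $\sigma_2(agb)\le\|a\|\sigma_2(g)\|b\|$ and $\|g\|\le\|a^{-1}\|\|agb\|\|b^{-1}\|$.
For the second, a unit vector of $U(gb)$ can be written $gbv/\|gb\|$ with $\|v\|=1$.
By \eqref{eq:svd}, its distance to $U(g)$ is at most $\sigma_2(g)\|b\|/\|gb\|\le\kappa(b)\eps(g)$.

The \emph{defect} of a pair $(g,h)$ is
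\[ D(g,h)=\log\frac{\|g\|\,\|h\|}{\|gh\|}=-\log\|\bar g\,\bar h\|. \]
It is nonnegative, and bounded above both by $\log\kappa(g)$ and by $\log\kappa(h)$.
Since $\|\Lambda^2(gh)\|\le\|\Lambda^2g\|\|\Lambda^2h\|$, we have
\begin{equation}\label{eq:submult}
\eps(gh)\le e^{2D(g,h)}\eps(g)\,\eps(h).
\end{equation}

\subsection{Semisimple Lie groups}\label{sec:semisimple}

For every simple root $\alpha$ of $G$, there exist a representation $\tau:G\to\SL(V)$ and a Euclidean norm on $V$ such that
\[ \forall g\in G,\quad\eps(\tau(g))=e^{-\alpha(\mu(g))}. \]
One takes an irreducible proximal representation whose highest weight is a multiple of the fundamental weight of $\alpha$, see \cite[Section 3]{GGKW}.

By the spectral radius formula, $\eps(h^n)^{1/n}$ converges to the ratio of the second largest to the largest modulus of an eigenvalue of $h$.
Hence $g$ is $\alpha$-proximal if and only if $\tau(g)$ is proximal.
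If $Q_\alpha(s)$ is finite for some $s$, then $\Gamma\cap\ker\tau$ is finite.
The map $\Gamma\to\tau(\Gamma)$ is then a quasi-isometry, and it sends elements of infinite order to elements of infinite order.
Virtual freeness of finitely generated groups is a quasi-isometry invariant \cite{DK}.
It is therefore enough to prove Theorem \ref{thm:anosov} for $\Gamma\subset\SL(V)$, with $\eps$ in place of $e^{-\alpha\circ\mu}$.

\subsection{Two lemmas of linear algebra}

The first lemma says that, for a matrix close to rank one, multiplications on the left and on the right affect the norm almost independently.
Estimates of this kind underlie the avalanche principle of Goldstein--Schlag \cite{GS}.

\begin{lemm}\label{lem:mixed}
If $a,b,g\in\GL(V)$ and $\kappa(a),\kappa(b)\le\kappa$, then
\[ \left|\log\frac{\|agb\|\,\|g\|}{\|ag\|\,\|gb\|}\right|\le4\kappa^2\eps(g). \]
\end{lemm}

\begin{proof}
We may assume that $\|a\|=\|b\|=\|g\|=1$.
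Let $a'\in\{1,a\}$ and $b'\in\{1,b\}$.
The numbers $\|a'gb'\|$ and $\|a'p_gb'\|$ are both at least $\kappa^{-2}$, and they differ by at most $\eps(g)$.
Their logarithms thus differ by at most $\kappa^2\eps(g)$.
As $p_g$ has rank one, $\|ap_gb\|\,\|p_g\|=\|ap_g\|\,\|p_gb\|$, and the lemma follows.
\end{proof}

\begin{lemm}\label{lem:powers}
Let $g\in\GL(V)$.
\begin{enumerate}
\item[$(i)$] If $g$ is proximal, then $\eps(g^n)$ decays exponentially as $n\to+\infty$.
\item[$(ii)$] Otherwise, there exists $c>0$ such that $\eps(g^n)\ge c/n^2$ for all $n\ge1$.
\item[$(iii)$] If all the eigenvalues of $g$ have modulus $1$, then the accumulation points of $g^n/\|g^n\|$, as $n\to+\infty$ or $n\to-\infty$, all have the same image and the same kernel.
\end{enumerate}
\end{lemm}

\begin{proof}
Item $(i)$ follows from the spectral radius formula.
For $(ii)$, by \eqref{eq:lip}, we may assume that $g$ is a complex matrix in Jordan form, of spectral radius $1$.
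Let $m$ be the largest size of a block whose eigenvalue has modulus $1$, so that $\|g^n\|=O(n^{m-1})$.
If $m=1$, two eigenvalues have modulus $1$ and $\|\Lambda^2g^n\|\ge1$.
If $m\ge2$, the upper right $2\times2$ minor of such a block of $g^n$ has modulus
\[ \binom n{m-2}^2-\binom n{m-1}\binom n{m-3}\sim\frac{n^{2m-4}}{(m-1)!\,(m-2)!}, \]
with the convention $\binom n{-1}=0$.
In both cases $(ii)$ follows.

For $(iii)$, write $g=ke^X$, where $X$ is nilpotent, and $k$ commutes with $X$ and generates a relatively compact group.
Let $j\ge0$ be maximal with $X^j\ne0$.
Every accumulation point is a nonzero multiple of $k'X^j$, with $k'$ invertible and commuting with $X$.
It has the same image and kernel as $X^j$.
\end{proof}

\subsection{Periods of words}

An integer $1\le p\le n$ is a \emph{period} of $w=a_1\dots a_n$ if $a_i=a_{i+p}$ for $1\le i\le n-p$.
We denote the least period by $\per(w)$, and set
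\[ \rep(w)=|w|/\per(w), \]
with $\rep(w)=0$ for the empty word.
A nonempty word $u$ is \emph{unbordered} if no nonempty proper prefix of $u$ is also a suffix of $u$.
Equivalently, $\per(u)=|u|$.
If $\E$ is a set of nonempty words, we write $L_\E$ for the language made of the empty word and of all factors of powers of elements of $\E$.
The next two facts are classical, see \cite{Lo}.

\begin{lemm}\label{lem:lyndon}
Every nonempty word $w$ is a factor of a power of an unbordered word of length $\per(w)$.
\end{lemm}

\begin{proof}
The prefix of $w$ of length $\per(w)$ is not a proper power.
Its least cyclic permutation in lexicographic order is thus a Lyndon word, and Lyndon words are unbordered.
\end{proof}

\begin{lemm}\label{lem:local}
Assume that all the words of $\E$ have length at most $N$.
Let $w$ be a finite or bi-infinite word of length at least $2N+2$, whose factors of length $2N+2$ all belong to $L_\E$.
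If $w$ is finite, then $w\in L_\E$.
Otherwise $w=\cdots uuu\cdots$ for some $u\in\E$.
\end{lemm}

\begin{proof}
Extend each factor of length $2N+2$ to a bi-infinite word $\cdots uuu\cdots$ with $u\in\E$, keeping its position.
Two consecutive extensions $(a_i)$ and $(b_i)$ have periods $p,q\le N$, and agree on $p+q$ consecutive positions, say $0\le i<p+q$.
For $0\le i<p$, we get $a_{i+q}=b_{i+q}=b_i=a_i$.
So $(a_i)$ also has period $q$, and it equals $(b_i)$.
All the extensions thus coincide.
\end{proof}

\section{Number of occurrences of a word across a cut}\label{sec:occ}

We now express the defect of a product in terms of its subwords.
Fix a finite alphabet $S$ and matrices $(A_a)_{a\in S}$.
We write $\eps(w)$ for $\eps(A_w)$ and $D(x,y)$ for $D(A_x,A_y)$, and we set $C_0=4\max_{a\in S}\kappa(A_a)^2$.

Given two words $x$ and $y$, denote by $x_i$ the \emph{suffix} of $x$ of length $i$, and by $y_j$ the \emph{prefix} of $y$ of length $j$.
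The \emph{number of occurrences of $w$ across the cut $(x,y)$} is
\[ n_{x,y}(w)=\#\left\{(i,j)\ \middle|\ 0\le i\le|x|,\ 0\le j\le|y|,\ x_iy_j=w\right\}. \]
It vanishes unless $w$ is a factor of $xy$.

\begin{lemm}\label{lem:defectsum}
For all words $x$ and $y$,
\[ D(x,y)\le C_0\sum_wn_{x,y}(w)\,\eps(w). \]
\end{lemm}

\begin{proof}
Let $f(i,j)=\log\|A_{x_iy_j}\|$, so that $f(0,0)=0$.
By telescoping in both variables,
\[ -D(x,y)=\sum_{i=0}^{|x|-1}\sum_{j=0}^{|y|-1}\big(f(i+1,j+1)-f(i+1,j)-f(i,j+1)+f(i,j)\big). \]
By Lemma \ref{lem:mixed}, the term of index $(i,j)$ has absolute value at most $C_0\,\eps(x_iy_j)$.
\end{proof}

The multiplicities $n_{x,y}(w)$ are unbounded in general, but they are bounded at suitable cuts.
Item $(ii)$ below is an elementary instance of the idea behind the critical factorization theorem \cite[Chapter 8]{Lo}.

\begin{lemm}\label{lem:mult}
Let $x$, $y$ and $w$ be words.
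\begin{enumerate}
\item[$(i)$] We have $n_{x,y}(w)\le1+\rep(w)$.
\item[$(ii)$] Assume that $x$ ends with an unbordered word $u$, that $y$ begins with $u$, and that $|x|<2|u|$.
Then $n_{x,y}(w)\le2$.
\end{enumerate}
\end{lemm}

\begin{proof}
A pair $(i,j)$ with $x_iy_j=w$ is determined by $i$.
Consider two such pairs $(i,j)$ and $(i+q,j-q)$, with $q>0$.

The word $w$ occurs in $xy$ at two positions that differ by $q\le|w|$, so $q$ is a period of $w$.
The possible values of $i$ thus lie between $0$ and $|w|$ and differ pairwise by at least $\per(w)$.
This gives $(i)$.

Moreover, the equality $x_{i+q}y_{j-q}=x_iy_j$ provides a word $z$ of length $q$ with $x_{i+q}=x_iz$ and $y_j=zy_{j-q}$.
This word is a suffix of $x$ and a prefix of $y$.
In the situation of $(ii)$, we must have $q\ge|u|$, for otherwise $z$ would be both a proper prefix and a suffix of $u$.
Since $0\le i<2|u|$, there are at most two values of $i$.
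\end{proof}

\section{Domination along summable languages}\label{sec:domination}

Throughout this section, $L$ is a nonempty language such that
\[ \Sigma=\sum_{w\in L}\eps(w)<+\infty. \]
We do not assume any proximality until the proof of Theorem \ref{thm:language}.

\begin{defi}[Exceptional words]
An unbordered word $u$ is \emph{exceptional} if all its powers belong to $L$ and $A_u$ is not proximal.
We denote by $\E$ the set of exceptional words.
\end{defi}

\subsection{Summability implies summability with multiplicities}

In view of Lemmas \ref{lem:defectsum} and \ref{lem:mult} $(i)$, we need the series to remain convergent when each word is weighted by $\rep(w)$.

\begin{prop}\label{prop:weighted}
The set $\E$ is finite, and
\[ \Sigma'=\sum_{w\in L\setminus L_\E}(1+\rep(w))\,\eps(w)<+\infty. \]
\end{prop}

\begin{proof}
Set $\Theta=e^{4C_0\Sigma}$.
Let $u$ be unbordered, and let $xy\in L$, where $x$ ends with $u$, $y$ begins with $u$ and $|x|<2|u|$.
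Lemmas \ref{lem:defectsum} and \ref{lem:mult} $(ii)$ give $D(x,y)\le2C_0\Sigma$.
By \eqref{eq:submult},
\begin{equation}\label{eq:theta}
\eps(xy)\le\Theta\,\eps(x)\,\eps(y).
\end{equation}
The point is that $\Theta$ does not depend on $u$.

Call an unbordered word $u\in L$ \emph{good} if $\Theta\,\eps(u)\le1/2$.
As $\Sigma$ is finite, all but finitely many unbordered words of $L$ are good.
Let $u$ be good, and assume that $vu^kv'\in L$, where $k\ge2$, $v$ is a proper suffix of $u$ and $v'$ is a proper prefix of $u$, both possibly empty.
Apply \eqref{eq:theta} once with $x=vu$, and then $k-2$ times with $x=u$.
This yields
\begin{equation}\label{eq:run}
\eps(vu^kv')\le\Theta\,\eps(vu)\,\eps(u^{k-1}v')\le\Theta\,2^{2-k}\,\eps(vu)\,\eps(uv').
\end{equation}
With $v$ and $v'$ empty, this inequality and Lemma \ref{lem:powers} $(ii)$ show that a good word is not exceptional.
Hence $\E$ is finite.

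The words with $\rep(w)<4$ contribute at most $5\Sigma$ to $\Sigma'$.
Let $w\in L\setminus L_\E$ satisfy $\rep(w)\ge4$.
By Lemma \ref{lem:lyndon}, we can write $w=vu^kv'$, with $u$ unbordered of length $\per(w)$, and $v,v'$ as above.
Then $\rep(w)<k+2$, and in particular $k\ge2$.
The word $u$ is not exceptional, since $w\notin L_\E$.

Consider first the words $w$ for which $u$ is good.
By \eqref{eq:run}, their contribution is at most
\[ \Theta\sum_{k\ge2}(k+3)2^{2-k}\sum_{(u,v):\,vu\in L}\eps(vu)\sum_{v':\,uv'\in L}\eps(uv'). \]
For each $u$, the last sum is at most $\Sigma$.
Furthermore, the map $(u,v)\mapsto vu$ is injective.
Indeed $|u|$ is a period of $vu$, and a smaller period of $vu$ would be a period of $u$.
So $\per(vu)=|u|$, and $u$ is the suffix of $vu$ of length $\per(vu)$.
The contribution is therefore at most $12\,\Theta\,\Sigma^2$.

There remain finitely many words $u$ that are neither good nor exceptional, and for each of them finitely many $v$ and $v'$.
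If some power of $u$ is not in $L$, only finitely many $k$ occur.
Otherwise $A_u$ is proximal, and $\eps(vu^kv')$ decays exponentially in $k$, by \eqref{eq:lip} and Lemma \ref{lem:powers} $(i)$.
In both cases the contribution is finite.
\end{proof}

\subsection{Only exceptional words create a large defect}

Define the \emph{depth} $r(x,y)$ of a cut as the largest integer $r\le\min(|x|,|y|)$ such that $x_ry_r\in L_\E$.
It measures how far the cut lies inside a power of an exceptional word.

\begin{prop}\label{prop:defect}
There exists $B>0$ such that, whenever $xy\in L$,
\[ D(x,y)\le B\,(1+r(x,y)). \]
\end{prop}

\begin{proof}
We use Lemma \ref{lem:defectsum}.
By Lemma \ref{lem:mult} $(i)$, the words outside $L_\E$ contribute at most $C_0\Sigma'$.
If $w\in L_\E$ and $x_iy_j=w$, then $\min(i,j)\le r(x,y)$, because $L_\E$ is stable under taking factors.
As $i+j=|w|$, this gives $n_{x,y}(w)\le2(1+r(x,y))$.
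We can thus take $B=C_0(\Sigma'+2\Sigma)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:language}}

We isolate a standard argument, which will serve again in section \ref{sec:boundary}.

\begin{lemm}\label{lem:decay}
Let $L'$ be a language on which $\eps(w)\to0$ as $|w|\to+\infty$.
If $D(x,y)$ is bounded over all $xy\in L'$, then $\eps(w)$ decays exponentially in $|w|$ on $L'$.
\end{lemm}

\begin{proof}
Let $B$ be a bound for $D$, and choose $n\ge1$ such that $e^{2B}\eps(x)\le1/2$ for all $x\in L'$ of length $n$.
If $xy\in L'$ and $|x|=n$, then $\eps(xy)\le\eps(y)/2$ by \eqref{eq:submult}.
Hence $\eps(w)\le2^{-\lfloor|w|/n\rfloor}$ on $L'$.
\end{proof}

Under the hypotheses of Theorem \ref{thm:language}, the set $\E$ is empty, so every cut has depth $0$.
The theorem follows from Proposition \ref{prop:defect} and Lemma \ref{lem:decay}. \qed

\section{Anosov property for groups with convergent Poincar\'e series}\label{sec:anosov}

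In this section, $\Gamma$ is a finitely generated subgroup of $\SL(V)$ with $\sum_{\gamma\in\Gamma}\eps(\gamma)<+\infty$.
Its finitely generated subgroups satisfy the same hypothesis.

\subsection{Normal forms}

Let $S$ be a finite symmetric generating set of $\Gamma$, totally ordered.
The \emph{normal form} of $\gamma$ is the first, in lexicographic order, of the shortest words that represent $\gamma$.
A factor of a normal form is a normal form, so normal forms make up a language $L$.
This language is in bijection with $\Gamma$, and the bijection preserves lengths.
Section \ref{sec:domination} therefore applies to $L$, with $A_a=a$.
If all the powers of a nonempty word $u$ lie in $L$, then $u$ represents an element of infinite order.

We give the Cayley graph the edges $\{\gamma,\gamma a\}$, for $a\in S$.
Summing the Poincar\'e series along its paths, as in \cite{LW2} and \cite{Ho}, gives the following.

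\begin{lemm}\label{lem:path}
If $g,h\in\Gamma$ are joined by a path that avoids the ball of radius $n$ around the identity, then
\[ \dist(U(g),U(h))\le\max_{a\in S}\kappa(a)\sum_{|\gamma|>n}\eps(\gamma). \]
\end{lemm}

\begin{proof}
We may assume that the path has no repeated vertex.
Apply \eqref{eq:lip} to each of its edges.
\end{proof}

\subsection{Convergence implies virtual freeness}

As in \cite{LW2}, we will conclude with the theorems of Grushko and Stallings.
We first exclude one-ended groups.

\begin{lemm}\label{lem:ends}
The group $\Gamma$ is not one-ended.
\end{lemm}

\begin{proof}
Assume that it is.
For each $n$, all but finitely many elements of $\Gamma$ lie in one component of the complement of the ball of radius $n$.
By Lemma \ref{lem:path}, $\dist(U(h),U(g^{-1}))$ tends to $0$ when both $|g|$ and $|h|$ tend to infinity.
The restriction of $\bar g$ to the line $U(g^{-1})$ has norm $1/\kappa(g)\le\eps(g)$.
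Using \eqref{eq:svd} for $h$, we obtain
\[ e^{-D(g,h)}=\|\bar g\,\bar h\|\le\eps(g)+\dist(U(h),U(g^{-1}))+\eps(h). \]
Hence $D(g,h)\to+\infty$ when both $|g|$ and $|h|$ tend to infinity.

Let $N$ bound the lengths of the exceptional words of $L$.
By Proposition \ref{prop:defect}, there exists $R\ge N+1$ such that $r(x,y)\ge N+1$ whenever $xy\in L$ and $|x|,|y|\ge R$.
Take $w\in L$ of length at least $2R$, and remove its first and last $R-N-1$ letters.
All the factors of length $2N+2$ of the remaining word belong to $L_\E$.
By Lemma \ref{lem:local}, so does the remaining word itself.

It follows that $\Gamma$ is the union of a finite set and of finitely many sets $g\langle u\rangle h$, with $u\in\E$.
It is thus covered by finitely many cosets of cyclic subgroups.
By Neumann's lemma \cite{Ne}, one of these subgroups has finite index.
So $\Gamma$ is virtually cyclic, and cannot be one-ended.
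\end{proof}

\begin{prop}\label{prop:free}
The group $\Gamma$ is virtually free.
\end{prop}

\begin{proof}
We use three classical results, for which we refer to \cite{DK}.
By Selberg's lemma, $\Gamma$ has a torsion-free subgroup $\Gamma_0$ of finite index.
By Grushko's theorem, $\Gamma_0$ is a free product of finitely many nontrivial, finitely generated, freely indecomposable groups.
By Stallings' theorem, each of them is infinite cyclic or one-ended.
Lemma \ref{lem:ends}, applied to these subgroups, excludes the second case.
\end{proof}

\subsection{Proof of Theorem \ref{thm:anosov}}

By section \ref{sec:semisimple}, we may work in $\SL(V)$.
Virtual freeness is Proposition \ref{prop:free}.
If all elements of infinite order are proximal, Theorem \ref{thm:language} applied to the normal forms gives $\eps(\gamma)\le Ce^{-c|\gamma|}$, which is the Anosov property.
Conversely, in a virtually free group, $|\gamma^n|$ grows linearly when $\gamma$ has infinite order.
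The Anosov property then makes $\eps(\gamma^n)$ decay exponentially, so $\gamma$ is proximal by Lemma \ref{lem:powers} $(ii)$.
This proves $(i)$.

Assume now that $\sum_\gamma\eps(\gamma)^{1/2}$ is finite.
Since $\eps\le1$, item $(i)$ applies.
If an element $\gamma$ of infinite order were not proximal, Lemma \ref{lem:powers} $(ii)$ would give $\sum_{n\ge1}\eps(\gamma^n)^{1/2}=+\infty$.
Hence $\Gamma$ is Anosov. \qed

\section{Transversality of the boundary maps}\label{sec:boundary}

This section is devoted to Theorem \ref{thm:boundary}.
By Proposition \ref{prop:free}, $\Gamma$ has a free subgroup $F$ of finite index, and $\partial\Gamma=\partial F$.
Fix a basis of $F$, and let $L$ be the language of reduced words.
We apply section \ref{sec:domination} to $L$, and let $N$ bound the lengths of its exceptional words.

\subsection{Construction of the maps}

Let $(f_n)$ be a sequence of $F$ converging to $\omega\in\partial F$.
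For $n$ and $m$ large, the segment from $f_n$ to $f_m$ in the Cayley tree avoids any given ball.
By Lemma \ref{lem:path}, $U(f_n)$ converges to a line $\xi(\omega)$ that depends only on $\omega$.
The same lemma shows that $\xi$ is continuous.
If $\gamma_n\in\Gamma$ converges to $\omega$, write $\gamma_n=f_nb_n$, with $f_n\in F$ and $b_n$ in a finite set.
Then $f_n\to\omega$, and $U(\gamma_n)\to\xi(\omega)$ by \eqref{eq:lip}.

The map $g\mapsto\check g=(g^{-1})^*$ is an automorphism of $\SL(V)$, and $\eps(\check g)=\eps(g^{-1})$.
So the same argument shows that $U(\check\gamma_n)$ converges to a line $\check\xi(\omega)$, continuous in $\omega$.
We set $\xi^*(\omega)=\check\xi(\omega)^\perp$.

If $\gamma_n\to\omega$ and $\gamma_n^{-1}\to\eta$, then $U(\gamma_n)\to\xi(\omega)$, $U(\gamma_n^*)\to\check\xi(\eta)$ and $\eps(\gamma_n)\to0$.
Together with \eqref{eq:svd}, this proves item $(i)$ of the theorem.

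Every point of $\partial\Gamma$ occurs as $\omega$, and as $\eta$, for some such sequence.
Applying item $(i)$ to the sequences $(g\gamma_n)$ and $(\gamma_ng^{-1})$, for $g\in\Gamma$, gives $\xi(g\omega)=g\xi(\omega)$ and $\xi^*(g\eta)=g\xi^*(\eta)$.

\subsection{Transversality fails exactly along nonproximal axes}

The next lemma relates transversality to the defect.

\begin{lemm}\label{lem:transverse}
Let $g_n,h_n\in\Gamma$ satisfy $g_n^{-1}\to\eta\in\partial\Gamma$ and $h_n\to\omega\in\partial\Gamma$.
If $\xi(\omega)\subset\xi^*(\eta)$, then $D(g_n,h_n)\to+\infty$.
Otherwise $D(g_n,h_n)$ is bounded.
\end{lemm}

\begin{proof}
From any subsequence, extract another along which $g_n$ and $h_n^{-1}$ converge in $\Gamma\cup\partial\Gamma$, and $\bar g_n\to p$, $\bar h_n\to q$.
By item $(i)$, $p$ has kernel $\xi^*(\eta)$ and $q$ has image $\xi(\omega)$.
Along this subsequence $e^{-D(g_n,h_n)}\to\|pq\|$, which vanishes if and only if $\xi(\omega)\subset\xi^*(\eta)$.
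\end{proof}

Let $\omega\ne\eta$ satisfy $\xi(\omega)\subset\xi^*(\eta)$.
The geodesic of the Cayley tree from $\eta$ to $\omega$ is labelled by a bi-infinite reduced word $(a_i)_{i\in\Z}$.
Assume that some factor of length $2N+2$ is not in $L_\E$.
After reindexing, this factor is $a_{-N-1}\dots a_N$.
After translating $(\omega,\eta)$ by an element of $F$, the vertex between $a_{-1}$ and $a_0$ is the identity.
Set $g_n=a_{-n}\dots a_{-1}$ and $h_n=a_0\dots a_{n-1}$, so that $g_n^{-1}\to\eta$ and $h_n\to\omega$.
The cut $(g_n,h_n)$ has depth at most $N$, so $D(g_n,h_n)\le B(1+N)$ by Proposition \ref{prop:defect}.
This contradicts Lemma \ref{lem:transverse}.

By Lemma \ref{lem:local}, the word $(a_i)$ is therefore $\cdots uuu\cdots$ for some $u\in\E$.
In other words, $(\omega,\eta)=(fu^+,fu^-)$ for some $f\in F$.
These are the fixed points of $fuf^{-1}$, which is not proximal.
As $\E$ is finite, there are finitely many orbits of such pairs.

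Conversely, let $\gamma\in\Gamma$ have infinite order, and assume that $\xi(\gamma^+)\not\subset\xi^*(\gamma^-)$.
We claim that $D(\gamma^m,\gamma^n)$ is bounded over $m,n\ge0$.
If it tended to infinity along some sequence, both $m$ and $n$ would tend to infinity, since $D(g,h)$ is at most $\log\kappa(g)$ and at most $\log\kappa(h)$.
This is excluded by Lemma \ref{lem:transverse}.
Lemma \ref{lem:decay}, applied to the powers of the single letter $\gamma$, now shows that $\eps(\gamma^n)$ decays exponentially.
Hence $\gamma$ is proximal.
This completes the proof of items $(ii)$ and $(iii)$. \qed

\section{Applications}\label{sec:applications}

\subsection{Relatively Anosov groups}\label{sec:relative}

We follow the definition of Zhu--Zimmer \cite{ZZ}.
A subgroup $\Gamma$ of $\SL(V)$ is \emph{relatively Anosov} if it is hyperbolic relative to some family $\mathcal P$ of subgroups, and if there are continuous equivariant maps $\xi$ and $\xi^*$, from the Bowditch boundary $\partial(\Gamma,\mathcal P)$ to lines and to hyperplanes, such that:
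\begin{itemize}
\item $\xi(\omega)\not\subset\xi^*(\eta)$ whenever $\omega\ne\eta$;
\item if $\gamma_n\to\omega$ and $\gamma_n^{-1}\to\eta$, then $\gamma_n\ell\to\xi(\omega)$, uniformly on compact sets of lines $\ell\not\subset\xi^*(\eta)$.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{thm:relative}]
The implication $(i)\Rightarrow(ii)$ holds for all relatively Anosov groups, whose limit set is the image of the Bowditch boundary \cite{ZZ}.

Assume $(ii)$, and let $\gamma$ be nonproximal of infinite order.
By Theorem \ref{thm:boundary} $(ii)$, the limit flags at $\gamma^+$ and $\gamma^-$ are not transverse, so they are equal.
The line $\xi(\gamma^+)$ is the image of an accumulation point of $\gamma^n/\|\gamma^n\|$ as $n\to+\infty$.
It therefore lies in the sum of the generalized eigenspaces of maximal modulus.
Likewise $\xi(\gamma^-)$ lies in the sum of those of minimal modulus.
As these lines coincide, all the eigenvalues have the same modulus, which is $1$.
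This is $(iii)$.

Assume $(iii)$.
Call \emph{exceptional} the pairs $\{\gamma^+,\gamma^-\}$, where $\gamma$ is nonproximal of infinite order.
They form finitely many orbits, by Theorem \ref{thm:boundary} $(iii)$.
Let $\mathcal P$ consist of the stabilizers of one pair in each orbit.
These are pairwise nonconjugate maximal two-ended subgroups, so they form an almost malnormal family of quasiconvex subgroups.
Hence $\Gamma$ is hyperbolic relative to $\mathcal P$ \cite[Theorem 7.11]{Bo2}, and $\partial(\Gamma,\mathcal P)$ is the quotient of $\partial\Gamma$ obtained by collapsing each exceptional pair to a point \cite{Tr}.
The quotient map is equivariant between two convergence actions.
So a sequence of $\Gamma$ that converges to a point of $\partial\Gamma$ also converges to its image in $\partial(\Gamma,\mathcal P)$.

By Lemma \ref{lem:powers} $(iii)$ and Theorem \ref{thm:boundary} $(i)$, both $\xi$ and $\xi^*$ are constant on each exceptional pair.
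They thus induce continuous equivariant maps on $\partial(\Gamma,\mathcal P)$.
Two distinct points of this quotient have lifts that do not form an exceptional pair, so the first property above follows from Theorem \ref{thm:boundary} $(ii)$.
The second follows from Theorem \ref{thm:boundary} $(i)$, after extracting subsequences along which $\gamma_n$ and $\gamma_n^{-1}$ converge in $\Gamma\cup\partial\Gamma$.
\end{proof}

\subsection{Degenerations of Anosov representations}

Let $\Gamma$ be an abstract finitely generated group.
A representation $\rho:\Gamma\to G$ is $\alpha$-Anosov if it has finite kernel and $\alpha$-Anosov image.
Set $Q_\rho(s)=\sum_{\gamma\in\Gamma}e^{-s\,\alpha(\mu(\rho(\gamma)))}$.
This series detects the boundary of the set of Anosov representations.

\begin{prop}
Let $\rho_n:\Gamma\to G$ converge pointwise to a representation $\rho$ that is not $\alpha$-Anosov.
Then $Q_{\rho_n}(1/2)\to+\infty$.
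If moreover $\rho(\gamma)$ is $\alpha$-proximal for every $\gamma$ of infinite order, then $Q_{\rho_n}(1)\to+\infty$.
\end{prop}

\begin{proof}
By Fatou's lemma, $Q_\rho(s)\le\liminf_nQ_{\rho_n}(s)$.
If $Q_\rho(s)$ were finite, with $s=1/2$ in the first case or $s=1$ in the second, then $\rho$ would have finite kernel, and Theorem \ref{thm:anosov} would apply to its image.
\end{proof}

\subsection{Optimality of the exponents}

We first show that the exponent $1/2$ cannot be improved.
The same examples show that the literal higher rank analogue of geometric finiteness fails between $1/2$ and $1$.

\begin{prop}
For every $s>1/2$, there exists a free subgroup $\Gamma$ of rank two of $\SL(3,\R)$ such that $\sum_{\gamma\in\Gamma}\eps(\gamma)^s<+\infty$, and which is not Anosov, not relatively Anosov and not transverse.
\end{prop}

\begin{proof}
We may assume that $s\le1$.
Let
\[ g_1=\begin{pmatrix}2&2&0\\0&2&0\\0&0&1/4\end{pmatrix}\quad\text{and}\quad g_2=hg_1h^{-1}, \]
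where neither $h$ nor $h^{-1}$ has a zero entry.
Then $\eps(g_i^n)=O(n^{-2})$ as $|n|\to\infty$.
The matrix $g_1^n/\|g_1^n\|$ converges to the elementary matrix $E_{12}$ as $n\to+\infty$, and to $E_{33}$ as $n\to-\infty$.
By the choice of $h$, the product of one of these limits with one of the corresponding limits for $g_2$ is nonzero, in either order.

Fix $M\ge1$, and call \emph{syllables of type $i$} the elements $g_i^{Mk}$ with $k\ne0$.
By the above, there exists $0<c<1/2$ with the following property for all large $M$.
If $a$ and $b$ are syllables of different types, then $\eps(a)\le c^2$, and $\bar a$ has norm at least $3c$ on $U(b)$.
If a unit vector $v$ spans a line within distance $c$ of $U(b)$, then
\[ \|\bar av\|\ge3c\sqrt{1-c^2}-c\ge c, \]
and $\bar av$ spans a line within distance $\eps(a)/c\le c$ of $U(a)$.
Consider a product $a_1\cdots a_k$ of syllables of alternating types.
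Starting from a vector that realizes the norm of $a_k$, we get by induction $\|\bar a_1\cdots\bar a_k\|\ge c^{k-1}$.
Hence
\[ \eps(a_1\cdots a_k)\le\prod_{j=1}^kc^{-2}\eps(a_j). \]
The sum of $(c^{-2}\eps(a))^s$ over all syllables $a$ is $O(M^{-2s})$, since $2s>1$.
For $M$ large it is smaller than $1$, and the sum of $\eps^s$ over all alternating products converges.

In particular, the representation of the free group defined by $g_1^M$ and $g_2^M$ has finite kernel, so it is faithful.
Its image contains $g_1^M$, which is not proximal and has eigenvalues of modulus different from $1$.
Theorems \ref{thm:anosov} and \ref{thm:relative} conclude the proof.
\end{proof}

The exponent $1$ is optimal for virtual freeness: a cocompact lattice of $\SL(2,\R)$ has critical exponent $1$ and is not virtually free.

It is also optimal in Theorem \ref{thm:language}.
Take for $L$ the factors of the Fibonacci word.
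It has $n+1$ words of length $n$, and no nonempty word has all its powers in $L$.
Assign the matrix $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ to both letters.
Then $\eps(w)$ is comparable to $|w|^{-2}$.
So $\sum_{w\in L}\eps(w)^s$ converges for every $s>1$, although $\eps(w)$ does not decay exponentially.

Finally, the fiber group of a closed hyperbolic $3$-manifold fibering over the circle has critical exponent $2$.
It is finitely generated and purely loxodromic, but not convex cocompact.
The best exponent for the equivalence in Theorem \ref{thm:anosov} $(i)$ is therefore at most $2$.

\end{document}
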